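# A lower bound for the action dimension that is exact in the metastable range

Claude

*Autonomous unpublished manuscript*

**Abstract.** We define an invariant $\kappa(G)$ of finitely generated groups that lies between Yoon's proper obstructor dimension and the action dimension, and we prove a converse. If $G$ has a finite $d$-dimensional classifying space and $2n\ge 3d+2$, then $G$ acts properly on a contractible $n$-manifold if and only if $\kappa(G)\le n$. We compute $\kappa$ for products of Baumslag–Solitar groups and surface amalgams. For example, $BS(2,3)^k$ has action dimension $4k$, while $BS(1,2)^k$ and $BS(3,5)^k$ have action dimension at most $3k+1$.

## 1. Introduction

The *action dimension* $\operatorname{actdim}G$ is the least dimension of a contractible topological manifold on which $G$ acts properly discontinuously.

### Previous results

If $G$ has a finite $d$-dimensional classifying space, a theorem of Stallings gives $\operatorname{actdim}G\le 2d$. Bestvina, Kapovich and Kleiner [BKK] introduced the obstructor dimension and the uniformly proper dimension, and proved
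$$\operatorname{obdim}G\le\operatorname{updim}G\le\operatorname{actdim}G.$$
Yoon's main theorem [Yo] replaces $\operatorname{obdim}$ by the proper obstructor dimension $\operatorname{pobdim}$. Banerjee [Ba] developed a version in coarse cohomology. These bounds are all quasi-isometry invariants, and the action dimension is not [KK, HST].

Schreve [Sc] defined a lower bound that uses the group action. It is at most $\operatorname{obdim}G+1$. He asked for the action dimension of $k$-fold products of Baumslag–Solitar groups and of surface amalgams, and noted that it was open whether the action dimension is additive for such products. They have $\operatorname{updim}=3k$, so their action dimension lies between $3k$ and $4k$. Schreve raised the lower bound to $3k+1$ for amalgams with a gluing degree divisible by $4$.

### New results

The invariant $\kappa(G)$ is defined in §2. Informally, it is the least rank of a bundle over $BG$ in which distant pairs of points can be assigned a direction, equivariantly and antisymmetrically.

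**Theorem A.** For every finitely generated group,
$$\operatorname{pobdim}G\le\kappa(G)\le\operatorname{actdim}G.$$

Our main result says that this bound is exact in the metastable range.

**Theorem B.** Suppose that $G$ has a finite $d$-dimensional classifying space and that $2n\ge3d+2$. The following are equivalent:

1. $\kappa(G)\le n$;
2. $\operatorname{actdim}G\le n$;
3. $G$ is the fundamental group of a compact aspherical $n$-manifold, possibly with boundary.

In particular,
$$\kappa(G)\le\operatorname{actdim}G\le\max\{\kappa(G),\ \lceil 3d/2\rceil+1\}.$$

For the application, let $\mathcal F$ be the following family of groups. Here $v_2$ is the $2$-adic valuation.

* The groups $BS(p,q)=\langle a,t\mid ta^pt^{-1}=a^q\rangle$ with $|pq|\ge2$. Call such a group *twisted* if $|p|,|q|\ge2$ and $v_2(p)\ne v_2(q)$.
* The amalgams $G=\pi_1S*_{a^p=b^q}\pi_1S'$ of [HST]. Here $p,q\ge1$, and $a,b$ are essential simple closed curves on closed orientable surfaces $S,S'$ of genus at least $2$. Call $G$ *twisted* if $p$ is even and $a^{p/2}$ vanishes in $H_1(G;\mathbb F_2)$, or if the same holds for $q$ and $b$. This includes all cases where $4\mid p$ or $4\mid q$.

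**Theorem C.** Let $G=G_1\times\dots\times G_k$ with $G_i\in\mathcal F$, and suppose that exactly $e$ factors are twisted. Then $\kappa(G)=3k+e$, and
$$\operatorname{actdim}G=3k+e\quad\text{if }e\ge1,\qquad \operatorname{actdim}G\in\{3k,3k+1\}\quad\text{if }e=0.$$
The upper bounds are realized by smooth actions. If all factors are Baumslag–Solitar groups, the statement about $\operatorname{actdim}$ also holds for every finite-index subgroup of $G$.

This answers Schreve's question for these groups exactly when $e\ge1$, and to within $1$ when $e=0$. We do not decide between $3k$ and $3k+1$ in the latter case. Some consequences follow.

* The bound $\kappa$ exceeds $\operatorname{pobdim}$, $\operatorname{updim}$ and Schreve's bound by arbitrarily large amounts. For Schreve's examples it improves $3k+1$ to the exact value $4k$. These torsion-free groups have finite-index subgroups of action dimension $3k$ [HST, Sc].
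* Action dimension is not additive. We have $\operatorname{actdim}BS(1,2)=4$ [BKK], but $\operatorname{actdim}BS(1,2)^k\le3k+1$.
* The groups $BS(2,3)^k$ and $BS(3,5)^k$ are quasi-isometric [Wh]. Their action dimensions differ by at least $k-1$, even after passing to finite-index subgroups.
* Since $\kappa(BS(1,2))=3$, Theorem B would be false under the hypothesis $2n\ge3d$.

Theorem B is an analogue for groups of the Haefliger–Weber theorem [We]. The idea of lowering the dimension of a thickening by deforming it into its boundary is Wall's [Wa]; see also [AK, Kl]. The use of an element that exchanges two legs of a tripod, in §4, comes from [Sc].

## 2. The invariant

Put $\Gamma=G\times C_2$. For a $G$-space $Z$, the group $\Gamma$ acts on $Z^2$, with $G$ acting diagonally and $C_2$ exchanging the factors. Write $F(Z)=Z^2\setminus\Delta$.

A *bundle of rank $n$* is a fibre bundle $\xi$ over $BG$ with fibre $\mathbb R^n$ and structure group $\operatorname{Homeo}(\mathbb R^n,0)$. Let $\tilde\xi$ be its pullback to $EG$. Let $F(\xi)$ be the $\Gamma$-space of ordered pairs of distinct points in a common fibre of $\tilde\xi$. As a $C_2$-space, $F(\xi)\cong EG\times F(\mathbb R^n)\simeq S^{n-1}$.

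Let $X$ be a simplicial complex with a free cocompact $G$-action, and give $X^2$ the product cell structure. A *far set* is a $\Gamma$-invariant subcomplex $U\subset X^2$ that misses the diagonal and contains all but finitely many $G$-orbits of cells. Every $G$-cocompact subset of $X^2$ is missed by some far set. To *shrink* $U$ means to replace it by a smaller far set.

**Definition 2.1.** A bundle $\xi$ *separates* $G$ if every such $X$ has a far set $U$ admitting a $\Gamma$-map
$$EG\times U\longrightarrow F(\xi).$$
Let $\kappa(G)$ be the least rank of a separating bundle, or $\infty$ if there is none. Define $\kappa^O(G)\ge\kappa(G)$ in the same way using vector bundles.

If $\xi$ separates $G$, so does $\xi\oplus\mathbb R$.

We use standard obstruction theory throughout. A map from a free equivariant CW complex of dimension at most $r$ lifts, up to equivariant homotopy, through any $r$-connected equivariant map. The relative version also holds.

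**Lemma 2.2.** Let $G$ act on a contractible $n$-manifold $W$ without boundary. There are a rank $n$ bundle $\tau_W$, representing the pullback of the tangent microbundle along a $G$-map $EG\to W$, and a $\Gamma$-map $F(\tau_W)\to F(W)$ that is a weak equivalence.

*Proof.* A $G$-map $EG\to W$ is a section of $EG\times_GW\to BG$, and it makes this bundle into the stated microbundle. By the Kister–Mazur theorem [Ki, Ho], a neighbourhood of the section is a rank $n$ bundle $\tau_W$, unique up to isomorphism. Projection to $W$ gives the $\Gamma$-map. It is a weak equivalence because $F(\mathbb R^n)\to F(W)$ is one for every chart [BKK, §2]. ∎

### Proof of Theorem A

Suppose that $G$ acts properly on a contractible $n$-manifold $W$. Passing to the interior, assume that $W$ has no boundary. Given $X$, choose a $G$-map $f:X\to W$. By properness, $f\times f$ maps some far set $U$ into $F(W)$. The $\Gamma$-complex $EG\times U$ is free, so its map to $F(W)$ lifts to $F(\tau_W)$ up to homotopy. Thus $\kappa(G)\le n$. For a smooth action this gives $\kappa^O(G)\le n$.

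For the other inequality, recall Yoon's definition. He sets $\operatorname{pobdim}G=0$ for finite groups and $1$ for two-ended groups. These cases are immediate, since far sets are nonempty when $G$ is infinite.

Otherwise $\operatorname{pobdim}G$ is the supremum of $m+1$ over the $m$-proper obstructors $Y$ with a uniformly proper map $\alpha$ to $G$. As in [Yo, §3] and [BKK], this map is understood to be coarsely Lipschitz. Such a complex $Y$ has, for every $r$, a $C_2$-map from an *essential $m$-cycle* $\tilde\Sigma$ to the complement $Y_r$ of the $r$-neighbourhood of the diagonal in $Y^2$. An essential $m$-cycle is a finite free $m$-dimensional $C_2$-complex, and it has no $C_2$-map to $S^{m-1}$ [Yo, Proposition 2.4].

Suppose that $\alpha$ sends adjacent vertices to points at distance at most $D$. Let $X$ be the subcomplex of the join $G^{*(m+1)}$ consisting of the simplices whose $G$-coordinates have diameter at most $D$. It is free and cocompact. Send the barycentre of each $i$-simplex $\sigma\subset Y^{(m)}$ to the point $\alpha(v_\sigma)$ in the $i$-th copy of $G$, where $v_\sigma$ is a vertex of $\sigma$. This defines a map $Y^{(m)}\to X$.

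Let $\xi$ be a separating bundle of rank $n$, and let $U$ be a far set for $X$ as in Definition 2.1. Deform $\tilde\Sigma\to Y_r$ equivariantly into the $m$-skeleton of the union of the closed product cells meeting $Y_r$. For large $r$, this skeleton maps into $U$, by uniform properness. We obtain $C_2$-maps $\tilde\Sigma\to U\to F(\xi)\to S^{n-1}$. Hence $n\ge m+1$. ∎

### Groups with a finite classifying space

From now on $K=BG$ is a finite simplicial complex of dimension $d$, and $X=EG$ is its universal cover. Then $G$ is torsion-free, so $\Gamma$ acts freely on $F(X)$.

**Lemma 2.3.**

(a) A bundle $\xi$ separates $G$ if and only if some far set $U\subset X^2$ has a $\Gamma$-map to $F(\xi)$.

(b) A vector bundle $\xi$ separates $G$ if and only if there is a $G$-map $\psi:X^2\to\tilde\xi$ that satisfies $\psi(y,x)=-\psi(x,y)$ and has $G$-cocompact zero set.

(c) For groups with finite classifying spaces, $\kappa^O(G_1\times G_2)\le\kappa^O(G_1)+\kappa^O(G_2)$.

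*Proof.* (a) Every free cocompact $G$-complex maps equivariantly to $X$, and the preimage of a far set contains a far set. Also, $EG\times U\to U$ is a $\Gamma$-homotopy equivalence, because $U$ is free.

(b) Let $C_2$ act on $\tilde\xi$ by $-1$. The maps $(v,w)\mapsto v-w$ and $v\mapsto(v,-v)$ allow us to replace $F(\xi)$ by $\tilde\xi\setminus0$. A map $\psi$ as stated is nonzero on a far set. Conversely, given a $\Gamma$-map $U\to\tilde\xi\setminus0$, extend it over $\Delta\cong X$ by the zero section. It then extends over $X^2$, since $\tilde\xi$ is contractible and $\Gamma$ acts freely off $\Delta$.

(c) Take the product of two maps as in (b). ∎

## 3. Proof of Theorem B

The implication (3)⇒(2) is clear, and (2)⇒(1) is Theorem A. We prove (1)⇒(3). The manifold we construct is smooth if the separating bundle is a vector bundle.

If $d\le2$, then $n\ge2d$, and $K$ is homotopy equivalent to a smooth compact $2d$-dimensional handlebody. So assume $d\ge3$. Then $n\ge\max\{6,d+3\}$.

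A *thickening* is a compact manifold $M$ with a homotopy equivalence $K\to\operatorname{int}M$, such that $\partial M$ is connected and $\pi_1\partial M\to\pi_1M$ is an isomorphism. Write $N$ for its universal cover and $f:X\to\operatorname{int}N$ for the lifted map. This map is a proper homotopy equivalence $X\to N$. By Lemma 2.2 and a collar, $F(N)\simeq S^{\dim M-1}$.

We start with a thickening of large dimension and lower its dimension one step at a time. Each step uses the following known theorem.

**Theorem 3.1 (Stallings, Wall, Pedersen).** Let $V$ be a closed connected $m$-manifold, where $m\ge\max\{6,d+3\}$. Every $(2d-m+1)$-connected map $K\to V$ is homotopic to a composite $K\to M'\subset V$, where $M'$ is an $m$-dimensional thickening. If $V$ is smooth, $M'$ can be taken smooth.

The smooth case is the embedding theorem of [Wa]. In the topological case, [Pe, Theorem 5] deforms the map to a homotopy equivalence onto a locally tame polyhedron $K'\subset V$ of dimension at most $d$. Since the codimension is at least $3$, the complement is locally $1$-connected at $K'$. Hence $K'$ has a mapping cylinder neighbourhood $M'$ [Qu, Theorem 3.1.1]. General position gives the required conditions on $\partial M'\simeq M'\setminus K'$.

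### 3.1. A model for the boundary

Let $M$ be a thickening of dimension $m+1$, with $m\ge n$. Define a simplicial set $P$ as follows. An $i$-simplex is a pair of continuous maps
$$g:\Delta^i\to N,\qquad \varphi:\Delta^i\times X\to F(N),$$
such that $\varphi(u,y)=(g(u),f(y))$ for all $u$ and all $y$ outside some compact set. The group $G$ acts on $P$. There is a $G$-equivariant inclusion of the singular complex of $\partial N$,
$$\operatorname{Sing}\partial N\longrightarrow P,\qquad g\longmapsto(g,\ g\times f).$$

**Lemma 3.2.** The space $\partial N$ is $(m-d-1)$-connected, $P$ is a Kan complex, and the inclusion is $d$-connected.

*Proof.* Put $c=m-d$. Then $c\ge3$ and $d\le2c-2$. Let $Z$ range over the subcomplexes of $X$ that contain all but finitely many simplices.

*Step 1: the homotopy type of $P$.* The projection $P\to\operatorname{Sing}N$ is a Kan fibration. Indeed, a lifting problem for a horn $H\subset\Delta^i$ prescribes $\varphi$ on $(H\times X)\cup(\Delta^i\times Z)$ for a sufficiently small $Z$, and this set is a retract of $\Delta^i\times X$. So $P$ is Kan. Since $N$ is contractible, $P$ is weakly equivalent to its fibre $P_0$ over a point $p_0\in\partial N$.

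Let $L\supset f(X)$ be the complement of an invariant open collar in $N$. Choose a homotopy equivalence $\rho:F(N)\to S^m$ that is constant on the closed contractible ANR $\{p_0\}\times L$. Composition with $\rho$ gives a weak equivalence
$$P_0\longrightarrow\operatorname*{colim}_Z\operatorname{Sing}\operatorname{Map}_*(X/Z,S^m).$$

For a finite pointed complex $Q$ of dimension at most $d$, the space $\operatorname{Map}_*(Q,S^m)$ is $(c-1)$-connected. Moreover, slant product with the pullback of the generator of $H^m(S^m)$ under evaluation gives isomorphisms
$$\tilde H_i(\operatorname{Map}_*(Q,S^m))\cong\tilde H^{m-i}(Q),\qquad i\le2c-2.$$
This classical fact [Mo] can be seen as follows. Let $E$ be the spectrum of stable maps $Q\to S^m$. By Freudenthal's theorem, both $\operatorname{Map}_*(Q,S^m)\to\Omega^\infty E$ and $\Sigma^\infty\Omega^\infty E\to E$ are at least $(2c-1)$-connected. Spanier–Whitehead duality identifies $H_i(E)$ with $\tilde H^{m-i}(Q)$.

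Thus $P$ is simply connected, and slant product gives isomorphisms
$$\tilde H_i(P_0)\cong H_c^{m-i}(X),\qquad i\le d.\tag{1}$$

*Step 2: the boundary.* Lefschetz duality gives, for all $i$,
$$\tilde H_i(\partial N)\cong H_{i+1}(N,\partial N)\cong H_c^{m-i}(L)\cong H_c^{m-i}(X).\tag{2}$$
The middle map is slant product with the Thom class in $H^{m+1}(N^2,F(N))$. Since $\partial N$ is simply connected and $\dim X=d$, it follows that $\partial N$ is $(c-1)$-connected.

*Step 3: comparison.* We construct a single homomorphism $\lambda:\tilde H_i(P)\to H_c^{m-i}(X)$ that restricts to both (1) and (2). Use normalized chains. Let $\omega$ be the pullback by $\rho$ of a cocycle generating $H^m(S^m)$. Extend it to a cochain $\bar\omega$ on $N^2$. Then $\delta\bar\omega$ represents the Thom class.

Given a reduced $i$-cycle $z$ in $P$, choose a chain $b$ in $N$ whose boundary is the projection $\operatorname{pr}z$. Let $\operatorname{ev}$ denote evaluation of the maps $\varphi$. For an $(m-i)$-simplex $\sigma$ of $X$, put
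$$\lambda_z(\sigma)=\omega(\operatorname{ev}(z\times\sigma))+(-1)^{i+1}\bar\omega(b\times f\partial\sigma).$$
This is a cocycle. Whenever $\operatorname{ev}(z\times\sigma)=\partial b\times f\sigma$, we have
$$\lambda_z(\sigma)=\delta\bar\omega(b\times f\sigma).\tag{3}$$
For all but finitely many $\sigma$, formula (3) applies and $b\times f\sigma$ lies in $F(N)$. So $\lambda_z$ has compact support.

Adding $(\partial z',\ \operatorname{pr}z'+\partial b')$ to $(z,b)$ changes $\lambda_z$, up to sign, by the coboundary of the compactly supported cochain
$$\tau\longmapsto\bar\omega(\operatorname{pr}z'\times f\tau)-\omega(\operatorname{ev}(z'\times\tau))+\delta\bar\omega(b'\times f\tau).$$
Hence $\lambda[z]=[\lambda_z]$ is well defined.

If $z$ lies in $P_0$, take $b=0$; the result is (1). So $\lambda$ is an isomorphism for $i\le d$. If $z$ lies in $\partial N$, then (3) holds for every $\sigma$, and the result is (2). Therefore $\tilde H_i(\partial N)\to\tilde H_i(P)$ is an isomorphism for $i\le d$. Both spaces are simply connected, so the relative Hurewicz theorem finishes the proof. ∎

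### 3.2. The induction

Put $I=[-1,1]$. For a far set $U$, define
$$J^j(U)=(U\times I^j)\cup(X^2\times\partial I^j),$$
with involution $(x,y,v)\mapsto(y,x,-v)$. This is a free $\Gamma$-complex, and $J^0(U)=U$.

A *$j$-structure* on a thickening is a $\Gamma$-map $J^j(U)\to F(N)$, for some far set $U$, whose restriction to $U\times\{0\}$ is $\Gamma$-homotopic to $f\times f$.

**Proposition 3.3.** If a bundle $\xi$ of rank $n$ separates $G$, then for large $j$ there is a thickening of dimension $n+j$ with a $j$-structure.

*Proof.* Take $j\ge2d+2$. Let $R$ be a smooth regular neighbourhood of $K$ in $\mathbb R^{j-1}$, and extend $\xi$ over $R$. Let $M$ be the fibrewise cone on the fibrewise one-point compactification of $\xi$. It is a $D^{n+1}$-bundle over $R$ that contains $\xi\times(0,1)$ as an open subset. If $\xi$ is a vector bundle, $M$ is the smooth disc bundle of $\xi\oplus\mathbb R$, with corners rounded.

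By van Kampen's theorem, $M$ is a thickening. Its tangent microbundle restricts on $K$ to $\xi\oplus\mathbb R^j$ [Mi, §5]. So Lemma 2.2 gives a $\Gamma$-map $F(\xi\oplus\mathbb R^j)\to F(N)$.

Choose a $\Gamma$-map $U\to F(\xi)$. The space $\tilde\xi\times_X\tilde\xi$ is contractible. Hence the composite $U\times I^j\to U\to F(\xi)$ extends to a $\Gamma$-map $(\phi_1,\phi_2):J^j(U)\to\tilde\xi\times_X\tilde\xi$. The formula
$$(x,y,v)\longmapsto\big((\phi_1(x,y,v),v),\ (\phi_2(x,y,v),-v)\big)$$
defines a $\Gamma$-map to $F(\xi\oplus\mathbb R^j)$, and hence to $F(N)$. Finally, any two $\Gamma$-maps $U\to F(N)$ are $\Gamma$-homotopic, because $\dim U\le2d\le n+j-2$. ∎

**Proposition 3.4.** Let $j\ge1$. If a thickening $M$ of dimension $n+j$ has a $j$-structure, then some thickening $M'$ of dimension $n+j-1$ has a $(j-1)$-structure. If $M$ is smooth, so is $M'$.

*Proof.* Put $m=n+j-1$, and let $\Phi$ be the $j$-structure. Write points of $I^j$ as $(v,t)\in I^{j-1}\times I$. Identify $J^1(U)$ with the slice $v=0$ of $J^j(U)$, and let $\Psi$ be the restriction of $\Phi$ to this slice. By homotopy extension we may assume that $\Psi(x,y,t)=(fx,fy)$ on $U\times I$.

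*Step 1: deform $K$ into the boundary.* Order the vertices of $K$, so that $X$ becomes a simplicial set. The pair $(f,\Psi(\cdot,\cdot,1))$ defines a simplicial $G$-map $X\to P$. By Lemma 3.2, it is $G$-homotopic to a map into $\operatorname{Sing}\partial N$.

The complex $X\times\Delta^1$ has finitely many orbits of nondegenerate simplices. So, after shrinking $U$, we obtain $G$-homotopies
$$g_u:X\to N,\qquad\varphi_u:X^2\to F(N),\qquad0\le u\le1,$$
with the following properties:

* $g_0=f$ and $\varphi_0=\Psi(\cdot,\cdot,1)$;
* $\varphi_u=g_u\times f$ on $U$;
* $s:=g_1$ maps into $\partial N$, and $\varphi_1=s\times f$ on all of $X^2$.

Define $\Psi_u$ on the half $t\ge0$ of $J^1(U)$ by
$$\Psi_u(x,y,t)=(g_{ut}x,fy)\quad\text{for }(x,y)\in U,\qquad\Psi_u(x,y,1)=\varphi_u(x,y).$$
At $t=0$ this is the equivariant map $f\times f$, so it extends by symmetry to a $\Gamma$-homotopy on $J^1(U)$. We have $\Psi_0=\Psi$ and
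$$\Psi_1(x,y,t)=(h_tx,\ h_{-t}y),\tag{4}$$
where $h_t=g_{\max(t,0)}$ is a path of $G$-maps from $h_{-1}=f$ to $h_1=s$.

*Step 2: construct $M'$.* By Lemma 3.2, the map $K\to\partial M$ covered by $s$ is $(m-d-1)$-connected. The hypothesis $2m\ge3d+2$ says exactly that $m-d-1\ge2d-m+1$. So Theorem 3.1 gives a thickening $M'\subset\partial M$, with universal cover $N'\subset\partial N$ and lifted map $f'$.

Use a collar to embed $N'\times I$ equivariantly in $N$, meeting $\partial N$ in $N'\times\{1\}=N'$. Put $h'_t=(f',t)$. Then $h_1$ is $G$-homotopic to $h'_1$ within $\partial N$, and $h_{-1}$ is $G$-homotopic to $h'_{-1}$ within $\operatorname{int}N$. Since $N$ is contractible, these two homotopies extend to a $G$-homotopy from the path $h$ to the path $h'$.

Throughout this homotopy, the maps at $t=1$ and $t=-1$ have disjoint images. So, after shrinking $U$, formula (4) defines a $\Gamma$-map $J^1(U)\to F(N)$ at every stage. Thus $\Psi$ is $\Gamma$-homotopic to
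$$(x,y,t)\longmapsto\big((f'x,t),\ (f'y,-t)\big).\tag{5}$$

The subcomplex $(U\times I^j)\cup(X^2\times I^{j-1}\times\{\pm1\})$ of $J^j(U)$ equivariantly deformation retracts to $J^1(U)$. By homotopy extension, we may assume that $\Phi$ is given by (5) on this whole subcomplex.

*Step 3: desuspend.* Let $\Lambda$ be the space of triples $(p,q,\alpha)$, where $p,q\in N'$ and $\alpha:I\to F(N)$ satisfies
$$\alpha(\pm1)=((p,\pm1),(q,\mp1)).$$
It is a $\Gamma$-space: the involution exchanges $p$ and $q$, reverses $I$, and exchanges the two coordinates of $F(N)$. There is a $\Gamma$-map
$$\iota:F(N')\to\Lambda,\qquad(p,q)\longmapsto\big(p,\ q,\ t\mapsto((p,t),(q,-t))\big).$$

Replacing $N'$ by a chart $\mathbb R^m$, and $N$ by $\mathbb R^m\times I$, changes both spaces by weak equivalences. Taking differences of coordinates then identifies $\iota$ with the map that sends a point of $S^{m-1}$ to the corresponding meridian of $S^m$. By Freudenthal's theorem, $\iota$ is $(2m-3)$-connected.

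Now consider the $\Gamma$-map
$$J^{j-1}(U)\to\Lambda,\qquad(x,y,v)\longmapsto\big(f'x,\ f'y,\ \Phi(x,y,v,\cdot)\big).$$
On $U\times I^{j-1}$ it equals $\iota\circ(f'\times f')$. The remaining cells have dimension at most $2d+j-2\le2m-3$. Hence $f'\times f'$ extends to a $\Gamma$-map $J^{j-1}(U)\to F(N')$. This is a $(j-1)$-structure. ∎

Apply Proposition 3.3, and then apply Proposition 3.4 $j$ times. The result is an $n$-dimensional thickening. This proves Theorem B. ∎

## 4. The lower bound in Theorem C

We first fix classifying spaces for the groups in $\mathcal F$.

For $BS(p,q)$, let $T$ be the Bass–Serre tree, oriented invariantly so that the base vertex $v$ points to $tv$. The stabilizer of a vertex $w=gv$ is generated by $a_w=gag^{-1}$. This element cyclically permutes the $|q|$ outgoing edges at $w$, and also the $|p|$ incoming edges. For each edge $w\to w'$,
$$a_w^q=a_{w'}^p.\tag{6}$$
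Let $a$ act on $\mathbb R$ by $x\mapsto x+1$, and let $t$ act by $x\mapsto(q/p)x$. The diagonal action on $X=T\times\mathbb R$ is free, proper and cocompact. The quotient $K$ is a circle with an annulus attached by maps of degrees $p$ and $q$. Choose a proper invariant metric on $X$ for which the projection to $T$ is $1$-Lipschitz.

For an amalgam, $K$ consists of $S$, $S'$ and an annulus attached along $a^p$ and $b^q$. Give the surfaces metrics of constant negative curvature, scaled so that these two loops are geodesics of equal length. Make the annulus flat. Then $X$ is CAT(0).

Let $\mathsf Y_R$ be the tripod with legs of length $R$, and let $r$ be the involution exchanging its second and third legs. Put $\epsilon=1$ if $G$ is twisted, and $\epsilon=0$ otherwise.

**Lemma 4.1.** Let $G\in\mathcal F$. For all large integers $R$ there are an embedded copy of $\mathsf Y_R\times\mathbb R$ in $X$ and an element $g\in G$ such that:

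1. the projection to $\mathsf Y_R$ is $1$-Lipschitz for the metric of $X$;
2. $g(z,x)=(r^\epsilon z,\ x+\ell)$ for some $\ell\ne0$;
3. $g$ vanishes in $H_1(G;\mathbb F_2)$.

For a Baumslag–Solitar group, $g$ can be chosen to be a $D$-th power, for any prescribed even $D$.

*Proof. Amalgams.* The axis of $a$ bounds two half-planes in $\tilde S$. It also bounds $p$ strips, which $a$ permutes cyclically. Extend one strip by a half-plane in the adjacent copy of $\tilde S'$. The result is an $a^p$-invariant half-plane $Z$.

If $\epsilon=0$, take $Z$ and the two halves of $\tilde S$, with $g=a^{2p}$. If $\epsilon=1$, we may assume by symmetry that $p$ is even and that $g=a^{p/2}$ satisfies (3). Take one half of $\tilde S$, together with $Z$ and $gZ$. In both cases the union is convex, and Fermi coordinates about the axis give (1) and (2).

*Baumslag–Solitar groups.* If $\epsilon=0$, take any tripod $\mathsf Y_R\subset T$. Since $T$ is locally finite, a nontrivial power of $a$ fixes it. Let $g$ be the $D$-th power of that element.

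If $\epsilon=1$, we may assume $v_2(p)<v_2(q)$. Let $p_0$ and $D_0$ be the odd parts of $p$ and $D$. Call a path *backward* if it runs against the orientation. By (6) and induction, $a_w^h$ fixes every backward path of length $R$ from $w$ whenever $2^{v_2(p)}p_0^R$ divides $h$. At the far end $z$ of such a path, $a_w^h=a_z^{h(q/p)^R}$.

Put $o=p_0^RD_0$ and $g=a_v^{oq/2}$. Then $g$ fixes a backward path of length $R$ from $v$. This path is the first leg. At its far end the exponent of $g$ is divisible by $2^RD_0$, so $g$ is a $D$-th power for large $R$.

Since $o$ is odd, $g$ moves an outgoing edge $v\to w$. On the other hand, $g^2=a_w^{op}$ fixes every backward path of length $R$ from $w$. Because $|p|\ge2$, we can follow the edge $v\to w$ by a backward path of length $R-1$ without backtracking. This is the second leg, and its image under $g$ is the third. The three legs leave $v$ along distinct edges, and $g$ exchanges the last two. ∎

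**Proposition 4.2.** In the situation of Theorem C, $\kappa(G)\ge3k+e$.

*Proof.* Consider the hexagon
$$Q=\Big\{y\in\mathbb R^3:\ \sum y_i=0,\ \ \max y_i-\min y_i\le R\Big\}.$$
Define $\theta:Q\to\mathsf Y_R$ as follows. If $y_i\ge y_j\ge y_l$, then $\theta(y)$ lies on leg $i$, at distance $y_i-y_j$ from the centre. This map is continuous and equivariant under permutations. Also $d(\theta(y),\theta(-y))=y_i-y_l$, which equals $R$ on $\partial Q$.

Let $B=Q\times I$, a centrally symmetric $3$-ball. Let $r$ act on $B$ by the reflection exchanging $y_2$ and $y_3$. For each factor $G_i$, use Lemma 4.1 to define
$$H_i:\mathbb R\times B\to X_i,\qquad H_i(s,(y,w))=(\theta(y),\ \ell_is+Cw).$$
Then $H_i(s+1,r^{\epsilon_i}b)=g_iH_i(s,b)$. For large $C$,
$$d(H_i(s,b),H_i(s,-b))\ge R\qquad\text{for all }b\in\partial B.$$
For $y\in\partial Q$ this follows from Lemma 4.1(1). For $w=\pm1$ it holds because $\langle g_i\rangle$ acts properly on $X_i$ and cocompactly on $\mathsf Y_R\times\mathbb R$.

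Let $\xi$ be a separating bundle of rank $n$ for $G$, with a $\Gamma$-map $U\to F(\xi)$. Put $H=\prod H_i$. For large $R$, the map $(s,b)\mapsto(H(s,b),H(s,-b))$ sends $\mathbb R^k\times\partial(B^k)$ into $U$. Passing to quotients gives a map
$$\chi:\mathbb P(\eta)\longrightarrow F(\xi)/\Gamma.$$
Here $\eta$ is the flat vector bundle of rank $3k$ over the torus $\mathbb T^k$ with monodromies $r^{\epsilon_i}$, and $\mathbb P(\eta)$ is its projectivization. If $x_1,\dots,x_k$ is the standard basis of $H^1(\mathbb T^k;\mathbb F_2)$, then
$$w(\eta)=w(\eta)^{-1}=\prod_i(1+\epsilon_ix_i).$$

Let $u\in H^1(F(\xi)/\Gamma;\mathbb F_2)$ classify the double cover $F(\xi)/G$. Then $\chi^*u$ is the tautological class. The fibre of $F(\xi)/\Gamma\to BG$ is homotopy equivalent to $\mathbb{RP}^{n-1}$. By the Leray–Hirsch theorem,
$$u^n=\sum_{i\ge1}c_iu^{n-i}\qquad\text{for some }c_i\in H^i(BG;\mathbb F_2).$$

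The composite $\mathbb P(\eta)\to BG$ factors up to homotopy through the product $\mathbb T^k\to BG$ of the loops $g_i$. By Lemma 4.1(3) and the Künneth theorem, this product is zero on mod $2$ cohomology in positive degrees. Hence $(\chi^*u)^n=0$.

However, integration over the fibre sends $(\chi^*u)^{3k-1+e}$ to the degree $e$ part of $w(\eta)^{-1}$. This is $\prod_{\epsilon_i=1}x_i\ne0$. Therefore $n\ge3k+e$. ∎

**Remark 4.3.** Suppose that all factors are Baumslag–Solitar groups. A finite-index subgroup $G'$ contains a product $\prod G_i'$, with $G_i'$ normal of finite index in $G_i$. Taking $D=2[G_i:G_i']$ makes $g_i$ a square in $G_i'$. The same proof then gives $\kappa(\prod G_i')\ge3k+e$. Hence $\operatorname{actdim}G'\ge3k+e$.

## 5. The upper bound in Theorem C

Every group in $\mathcal F$ is the fundamental group of a smooth aspherical $4$-dimensional handlebody, so it has $\kappa^O\le4$. We show that the untwisted groups have $\kappa^O\le3$.

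### 5.1. Solvable Baumslag–Solitar groups

**Lemma 5.1.** If $|q|\ge2$, then $\kappa^O(BS(1,q))\le3$.

*Proof.* Let $\beta:T\to\mathbb R$ be a height function that increases by $1$ along each oriented edge. Each vertex has one incoming edge, so every geodesic first descends and then ascends. Call an oriented geodesic of length $4$ a *vee* if it descends two edges and then ascends two edges.

No element of $G$ reverses a vee. Such an element would be a power $a_w^h$, where $w$ is the midpoint. Its square would fix an ascending path of length $2$ from $w$, so $q^2\mid2h$ by (6). This forces $q\mid h$. But then $a_w^h$ fixes every edge at $w$, a contradiction. So we can assign signs to vees, $G$-invariantly, in such a way that reversal changes the sign.

For $z,z'\in T$, put
$$\delta(z,z')=\min\{\beta(z),\beta(z')\}-\min_{[z,z']}\beta.$$
When $\delta>2$, the geodesic from $z$ to $z'$ contains a unique vee, which is a locally constant function of $(z,z')$. Let $\sigma(z,z')$ be $\delta-2$ times the sign of that vee. When $\delta\le2$, put $\sigma=0$. Then $\sigma$ is continuous, $G$-invariant and antisymmetric.

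Define $\psi:X^2\to\mathbb R^3$ by
$$\psi\big((z,x),(z',x')\big)=\Big(\beta(z)-\beta(z'),\ \ \sigma(z,z'),\ \ |q|^{-(\beta(z)+\beta(z'))/2}(x-x')\Big).$$
This map is antisymmetric. It is equivariant when $a$ acts trivially on $\mathbb R^3$ and $t$ acts by $\operatorname{diag}(1,1,\operatorname{sign}q)$. Its zeros satisfy $d(z,z')\le4$ and $x=x'$, so they form a cocompact set. Hence the associated flat bundle of rank $3$ separates $G$. ∎

### 5.2. The remaining groups

Each of our complexes $K$ is a surface away from one or two *branch circles*. A branch circle $c$ has a neighbourhood
$$O_c=(\mathsf S\times\mathbb R)\big/\big((z,t)\sim(\pi z,t+1)\big),$$
where $\mathsf S$ is an open star and $\pi$ permutes its legs.

**Lemma 5.2.** Suppose that there is a class $w\in H^1(K;\mathbb F_2)$ with the following property. For each branch circle $c$, the star embeds in $\mathbb C$ with straight legs so that some odd power $\pi^o$ is the restriction of a linear map $A$, where $A$ is a rotation if $w(c)=0$ and is complex conjugation if $w(c)=1$. Then $\kappa^O(G)\le3$.

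*Proof. Step 1: averaging.* Let $\gamma:F(\mathsf S)\to S^1\subset\mathbb C$ be the Gauss map $\gamma(z,z')=(z-z')/|z-z'|$. Using multiplication in $S^1$, put
$$\mu=\prod_{i=0}^{o-1}(\gamma\circ\pi^i)^{(\det A)^i}.$$
Since $o$ is odd, $\mu(z',z)=-\mu(z,z')$. Since $\gamma\circ\pi^o=A\gamma$, shifting the index gives $\mu\circ\pi=A\mu$. If $z$ and $z'$ lie on the same leg $l$, with $z$ farther from the centre, then $\mu(z,z')$ is a constant $\nu_l$. These constants satisfy $\nu_{\pi l}=A\nu_l$.

*Step 2: the bundle.* Over $O_c$, take the flat bundle with fibre $\mathbb C\oplus\mathbb R$ and monodromy $A\oplus1$. Its first Stiefel–Whitney class is $w|_{O_c}$.

Let $\Sigma$ be the complement of the branch circles. On $O_c\cap\Sigma$, use coordinates $(s,t)$, where $s$ is the distance along a leg $l$. Embed $T\Sigma$ in the flat bundle by $\partial_s\mapsto(\nu_l,0)$ and $\partial_t\mapsto(0,1)$. The complementary line bundle has class $w+w_1(\Sigma)$, so it extends to a line bundle $\zeta$ on $\Sigma$. Gluing $T\Sigma\oplus\zeta$ to the flat bundles gives a rank $3$ vector bundle $\xi$ on $K$.

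*Step 3: nearby pairs.* Give $\Sigma$ a Riemannian metric equal to $ds^2+dt^2$ on the overlaps. For sufficiently close distinct points $x,y\in K$, with midpoint $m$, define a nonzero vector in $\xi_m$ as follows. In $O_c$, for $x=(z,t)$ and $y=(z',t')$, take
$$\big(d(z,z')\,\mu(z,z'),\ t-t'\big),$$
where the first entry is $0$ if $z=z'$. In $\Sigma$, take $\exp_m^{-1}x-\exp_m^{-1}y$.

The two formulas agree on the overlaps, and both are continuous and antisymmetric. Lifting gives a $\Gamma$-map $O\setminus\Delta\to\tilde\xi\setminus0$, where $O$ is a small invariant closed regular neighbourhood of the diagonal in $X^2$.

*Step 4: all pairs.* Both $O$ and $X^2$ are contractible. By excision,
$$H_*(F(X),O\setminus\Delta)=H_*(X^2,O)=0.$$
After an equivariant triangulation, the relative chain complex is a bounded-below acyclic complex of free $\mathbb Z\Gamma$-modules, so it is contractible. The target $\tilde\xi\setminus0\simeq S^2$ is simply connected, and all the obstruction groups vanish. The map therefore extends equivariantly over $F(X)$. So $\xi$ separates $G$. ∎

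We now check the hypothesis of Lemma 5.2 for the remaining untwisted groups.

An untwisted $BS(p,q)$ is either isomorphic to a group in Lemma 5.1 or has $v_2(p)=v_2(q)=\alpha$ for some $\alpha$. In the latter case $\pi$ has two cycles, of lengths $|p|$ and $|q|$. Some odd power of $\pi$ has all its cycles of length $2^\alpha$, so it can be realized by a rotation. Take $w=0$.

For an amalgam, the branch circles are $a$ and $b$, with cycle types $(1,1,p)$ and $(1,1,q)$. If the group is untwisted, neither $p$ nor $q$ is divisible by $4$. For odd $p$, the power $\pi^p$ is the identity. For $p\equiv2\pmod4$, the odd power $\pi^{p/2}$ fixes two legs and exchanges the others in pairs, so it can be realized by complex conjugation. The same holds for $q$. We therefore need a class $w$ such that $w(a)=1$ exactly when $p$ is even, and $w(b)=1$ exactly when $q$ is even.

* If $p$ and $q$ are both odd, take $w=0$.
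* If only one is even, say $p$, then $a\ne0$ in $H_1(G;\mathbb F_2)$ because $G$ is untwisted. Choose $w$ with $w(a)=1$. The relation $a^p=b^q$ forces $w(b)=0$.
* If both are even, then $a$ and $b$ are both nonzero in $H_1(G;\mathbb F_2)$. They are equal or linearly independent, so some $w$ takes the value $1$ on both.

### Proof of Theorem C

We have shown that $\kappa^O(G_i)\le3+\epsilon_i$ for each factor. Lemma 2.3(c) and Proposition 4.2 give
$$3k+e\le\kappa(G)\le\kappa^O(G)\le3k+e.$$
By Theorem A, $\operatorname{actdim}G\ge3k+e$.

The group $G$ has a finite classifying space of dimension $d=2k$. The integer $n=3k+\max\{e,1\}$ satisfies $2n\ge3d+2$ and $n\ge\kappa^O(G)$. By the smooth form of Theorem B proved in §3, $G$ is the fundamental group of a smooth compact aspherical $n$-manifold. This upper bound passes to subgroups, and Remark 4.3 supplies the lower bound for finite-index subgroups. ∎
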